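# Flecnodal divisors and the Guth–Katz incidence theorem in all dimensions

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

Guth and Katz [GK] proved sharp incidence bounds for lines in $\mathbb R^3$ that do not cluster in planes or quadrics. We settle the problem of extending their theorem to all dimensions: clustering in varieties *of bounded degree* is the only obstruction to the expected bounds.

Fix $n\ge2$ and $e\ge1$. A **curve** is an irreducible algebraic curve of degree at most $e$ in $\mathbb A^n$, over an algebraically closed field $K$. Real curves are regarded as complex ones. An irreducible variety is **small** if it is a point, or has dimension $j\ge1$ and degree at most $(je)^j$.

For a set $\Gamma$ of $N$ curves, let $B_j$ be the largest number of them in a small $j$-dimensional variety. Thus $B_n=N$. Write $I(\mathcal P,\Gamma)$ for the number of incidences with a point set $\mathcal P$. A point is *two-rich* if it lies on at least two curves.

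### Previous results

These are the strongest results I know. They are recalled without access to the literature.

* In dimension three, Kollár [K] and Guth–Zahl [GZ1] extended the Guth–Katz bound on two-rich points to other fields, the latter also to curves.
* For lines in $\mathbb R^4$, Sharir–Solomon [SS] proved Corollary 3 below with an extra factor $2^{c\sqrt{\log m}}$ on the terms $m^{2/5}N^{4/5}$ and $m$.
* For curves in $\mathbb R^4$, Guth–Zahl [GZ2] bounded the number of two-rich points by $O_\varepsilon(N^{4/3+3\varepsilon})$, provided low-degree hypersurfaces and surfaces contain at most $N^{2/3+2\varepsilon}$ and $N^{1/3+\varepsilon}$ curves respectively.
* In $\mathbb R^n$, Sharir–Sheffer–Solomon [SSS] obtained the leading term of Theorem 1 up to a factor $m^\varepsilon$. Their clustering terms are larger, and their degree thresholds depend on $\varepsilon$.
* Walsh [Wa] proved bounds of the shape of Theorem 2 over all fields. They require control of (number of curves in $W$)$/\deg W$ for varieties $W$ of *arbitrarily large* degree.

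### New results

**Theorem 1.** Let $\mathcal P\subset\mathbb R^n$ consist of $m$ points, and let $\Gamma$ consist of $N$ curves in $\mathbb C^n$. Suppose any $k$ distinct points of $\mathcal P$ lie together on at most $\lambda$ curves of $\Gamma$, where $k\ge2$. Put $\tau_j=j(k-1)+1$. Then
$$I(\mathcal P,\Gamma)\le m+C\Big(N+\sum_{j=2}^n m^{k/\tau_j}N^{1-k/\tau_j}B_j^{(k-1)/\tau_j}\Big),\qquad C=C(n,e,k,\lambda).$$
In particular, lines with $B_j=O(N^{(j-1)/(n-1)})$ for all $j$ satisfy the sharp bound
$$I(\mathcal P,\Gamma)=O\big(m^{2/(n+1)}N^{n/(n+1)}+m+N\big).\tag{1}$$

**Theorem 2.** There are $C,c_0>0$, depending only on $n,e$, with the following property. Suppose $\operatorname{char}K=0$, or $\operatorname{char}K=p$ and $B_j\le c_0p^{j-1}$ for $3\le j\le n$. Then $\Gamma$ has at most
$$CN\sum_{j=2}^nB_j^{1/(j-1)}$$
two-rich points. If $B_j=O(N^{(j-1)/(n-1)})$ for all $j$, this is $O(N^{n/(n-1)})$, which is sharp.

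**Corollary 3.** Take $m$ points and $N$ lines in $\mathbb R^4$, with at most $q_3$ lines in any hyperplane or quadric and at most $q_2$ in any 2-plane. The number of incidences is
$$O\big(m^{2/5}N^{4/5}+m^{1/2}N^{1/2}q_3^{1/4}+m^{2/3}N^{1/3}q_2^{1/3}+m+N\big).$$

All three follow from a geometric theorem. Say that a closed set has **complexity** at most $d$ if it is the common zero set of polynomials of degree at most $d$, where $d\ge1$.

**Theorem 4.** There is $C=C(n,e)$ with the following property. Let $X\subset\mathbb A^n$ have complexity at most $d$, and let $\operatorname{char}K$ be $0$ or greater than $Cd$. Then each $x\in X$ can be labelled by a small variety $V_x\ni x$, with $\dim V_x\le\dim X$, so that on every curve $\gamma\subset X$ the label is constant outside at most $Cd$ points.

The constants $C$ come from a compactness argument and are not computed. I do not claim that the threshold $(je)^j$ is optimal.

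### The method

Bauer and Rams [BR], following Salmon and Segre, use contact conditions of bounded order to put all lines of a smooth degree-$d$ surface into a flecnodal divisor, cut out in degree linear in $d$. They then separate reduced from multiple components: a reduced line has intersection number only $12d-26$ with the rest of the divisor.

We carry out both steps on arbitrary varieties. Sections 3 and 4 construct a flecnodal divisor cut out in degree $O(d)$. Section 5 shows that equations of degree $O(d)$ always make some component reduced. Removing such components one at a time proves Theorem 4.

## 2. Standard facts

Implied constants depend only on $n,e$, and on $k,\lambda$ where these occur.

An intersection has complexity at most the maximum of the complexities, and a union at most their sum. An irreducible variety of degree $\delta$ has complexity at most $\delta$. By Bézout's theorem, a curve not contained in a set of complexity $d$ meets it in at most $ed$ points. Hence polynomials of degree at most $E$ restrict to a space of dimension at most $eE+1$ on a curve.

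We also use the following results.

**(A)** (Chardin [C].) On an irreducible variety of dimension $j$ and degree $\delta$, polynomials of degree at most $t$ restrict to a space of dimension at most $\delta\binom{t+j}{j}$.

**(B)** (Wiebe [Wi].) Let $z_1,\dots,z_c$ be a regular system of parameters of a regular local ring. If $f_a=\sum_b M_{ab}z_b$, for $1\le a\le c$, form a system of parameters, then $\det M\notin(f_1,\dots,f_c)$.

**(C)** (Generic flatness and EGA IV, 9.7.7.) Let $R$ be a Noetherian domain. Suppose finitely many polynomials over $R$ generate a prime ideal over $\overline{\operatorname{Frac}R}$. After inverting one nonzero element of $R$, every specialization to an algebraically closed field defines an irreducible variety of the same dimension and degree.

**(D)** (Polynomial partitioning [GK].) Given $m$ points in $\mathbb R^j$ and $D\ge1$, there is a nonzero real polynomial $f$ of degree at most $D$ such that each connected component of $\mathbb R^j\setminus Z(f)$ contains $O(m/D^j)$ of the points.

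**(E)** (Barone–Basu [BB].) Removing the zeros of a polynomial of degree at most $D$ from the real points of a curve leaves $O(D)$ connected components.

## 3. Ruling derivations

Let $v$ be a derivation of a $\mathbb Q$-algebra $A$, and let $\mathfrak q$ be a prime ideal. The largest $v$-stable ideal inside $\mathfrak q$ is
$$\mathfrak q^v=\{a:v^ia\in\mathfrak q\text{ for all }i\ge0\}.$$
As is well known, it is prime: it is the kernel of the homomorphism $a\mapsto\sum_i(v^ia)t^i/i!$ into $(A/\mathfrak q)[[t]]$.

In this section $L$ is a field of characteristic zero with commuting derivations $\partial_1,\dots,\partial_j$. We are given $\eta\in L^n$ with $\partial_a\eta_b=\delta_{ab}$ for $a,b\le j$. The derivations extend uniquely to $\bar L$. Put $\Theta=\bigoplus_a\bar L\partial_a$.

Call a derivation $v$ of an extension field of $L$ **ruling** if
$$\operatorname{rank}\big(v^i(\eta^\alpha)\big)_{i\ge0,\ |\alpha|\le E}\le eE+1\qquad\text{for every }E\ge1.\tag{2}$$
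The model is a vector field whose trajectories are curves of degree at most $e$.

Let $\mathcal F\subset\Theta$ be the smallest $\bar L$-subspace that is closed under brackets and contains all ruling elements of $\Theta$. Let $L^{\mathcal F}$ be the set of elements of $L$ killed by $\mathcal F$.

The next lemma adapts the argument of Campana, Nadel and Kollár–Miyaoka–Mori that bounds the degree of a variety connected by chains of curves.

**Lemma 5.** There is a small variety over $\bar L$, of dimension at most $j$ and containing $\eta$, whose ideal is generated by polynomials with coefficients in $L^{\mathcal F}$.

*Proof.* Let derivations act coefficientwise on $\bar L[T_1,\dots,T_n]$. Let $\mathfrak p_0$ be the maximal ideal of $\eta$. If $\mathfrak p_i$ is not stable under some ruling $v\in\Theta$, put $\mathfrak p_{i+1}=\mathfrak p_i^v$. This strictly decreasing chain of primes stops at some $\mathfrak p=\mathfrak p_r$, and $r\le\dim Z(\mathfrak p)$.

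The elements of $\Theta$ preserving $\mathfrak p$ form a subspace closed under brackets, so $\mathfrak p$ is $\mathcal F$-stable. By construction it is the largest $\mathcal F$-stable ideal inside $\mathfrak p_0$.

*Coefficients.* The group $\operatorname{Gal}(\bar L/L)$ permutes the ruling elements of $\Theta$, so it preserves $\mathfrak p$. The reduced echelon basis of $\mathfrak p_{\le E}$, with respect to the monomials, therefore has coefficients in $L$. If $P$ belongs to this basis and $v\in\mathcal F$, then $vP\in\mathfrak p_{\le E}$ vanishes in every pivot position. Thus $vP=0$. For large $E$ this basis generates $\mathfrak p$.

*Dimension.* Put $s=\dim\mathcal F\le j$. After renumbering coordinates, $\mathcal F$ has a basis $v_1,\dots,v_s$ with $v_a\eta_b=\delta_{ab}$ for $a,b\le s$.

Suppose $\mathfrak p\cap\bar L[T_1,\dots,T_s]$ is nonzero, and choose a nonzero element $P$ of least order at $\eta$. This order is positive. Since $v_a(T_b-\eta_b)=-\delta_{ab}$, some $v_aP$ has order exactly one less, a contradiction. Hence $\dim Z(\mathfrak p)\ge s$.

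*Degree.* Let $\mathcal D_l$ be the $\bar L$-span of the compositions of at most $l$ elements of $\mathcal F$, including the identity. The Leibniz rule and closure under brackets give
$$\dim\mathcal D_l\le\binom{l+s}{s},\qquad \mathcal D_l\mathcal D_{l'}\subset\mathcal D_{l+l'},\qquad [v,\mathcal D_l]\subset\mathcal D_l\quad(v\in\mathcal F).$$
Fix $E$. Put $\mu=(\eta^\alpha)_{|\alpha|\le E}$ and $O_l=\mathcal D_l\mu$.

Let $v\in\Theta$ be ruling. Once a vector $v^i\mu$ lies in the span of its predecessors, all later ones lie in that span. So (2) gives $v^i\mu\in O_{eE}$ for all $i$. Commuting $v$ to the right gives $v^a\mathcal D_l\subset\sum_i\mathcal D_lv^i$. Therefore
$$v^aO_l\subset O_{l+eE}\qquad\text{for all }a\ge0.\tag{3}$$

Pair polynomials of degree at most $E$ with vectors through their coefficients, so that $\langle P,\mu\rangle=P(\eta)$. We claim that $O_{ieE}^\perp\subset\mathfrak p_i$.

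This is clear for $i=0$. Assume it for $i$, and let $\mathfrak p_{i+1}=\mathfrak p_i^v$. The span $S$ of all $v^aO_{ieE}$ is $v$-stable, so $S^\perp$ is $v$-stable by the Leibniz rule. Since $S^\perp\subset\mathfrak p_i$, we get $S^\perp\subset\mathfrak p_{i+1}$. By (3), $O_{(i+1)eE}^\perp\subset S^\perp$. This proves the claim.

Consequently, for every $E$,
$$\dim\big(\bar L[T]_{\le E}/\mathfrak p_{\le E}\big)\le\binom{reE+s}{s}.$$
Thus $\dim Z(\mathfrak p)=s$ and $r\le s$. If $s\ge1$, comparing leading coefficients gives $\deg Z(\mathfrak p)\le(se)^s$. ∎

The next lemma replaces the Monge–Salmon–Cayley theorem.

**Lemma 6.** Let $w$ be a ruling derivation of a field $M\supset L$. Suppose that

1. $w(f)=\sum_{a\le j}w(\eta_a)\partial_af$ for all $f\in L$;
2. $w(\eta_1),\dots,w(\eta_j)\in L[\kappa]$ for a finite tuple $\kappa$ in $M$ with $w\kappa=0$.

Then $w$ kills $L^{\mathcal F}$.

*Proof.* Suppose $b\in L^{\mathcal F}$ and $w(b)\ne0$. The finitely generated $L$-algebra $A=L[\kappa,1/w(b)]$ is $w$-stable. Since $w(b)\in L[\kappa]$, we may assume that $\kappa_1,\dots,\kappa_r$ is a transcendence basis of its fraction field over $L$.

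After inverting some nonzero $\phi\in L[\kappa_1,\dots,\kappa_r]$, the algebra $A$ becomes finite over the corresponding localization of that polynomial ring. Choose $q\in\mathbb Q^r$ with $\phi(q)\ne0$. The ideal $\mathfrak a=(\kappa_i-q_i)_{i\le r}$ of $A$ is proper and $w$-stable, and $A/\mathfrak a$ is finite over $L$.

Let $\mathfrak n$ be a minimal prime over $\mathfrak a$. Since $\mathfrak a\subset\mathfrak n^w\subset\mathfrak n$, it is $w$-stable. Embed the field $A/\mathfrak n$ in $\bar L$ over $L$. The induced derivation agrees on $L$, hence on $A/\mathfrak n$, with
$$v=\sum_a\overline{w(\eta_a)}\,\partial_a\in\Theta.$$
Condition (2) is the vanishing of minors, so it passes from $w$ to $v$. Thus $v\in\mathcal F$. But $v(b)=\overline{w(b)}\neq0$, because $w(b)$ is a unit of $A$. This is a contradiction. ∎

## 4. The flecnodal divisor of a chart

Fix $1\le j<n$, put $c=n-j$, and write the coordinates as $(x_1,\dots,x_j,y_1,\dots,y_c)$. A **chart** is a nonempty irreducible set
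$$U=Z(g_1,\dots,g_c)\setminus Z(h)$$
on which $\Delta=\det(\partial g_a/\partial y_b)$ has no zero. It is étale over $\mathbb A^j$, so the $\partial/\partial x_a$ extend to commuting derivations $\partial_a$ of $K[U]$.

Let $\mathcal R$ be the polynomial ring over $\mathbb Z$ in the $x_a$ and formal symbols $\partial^\alpha y_b$, for $\alpha\in\mathbb N^j$. It carries the obvious derivations and contains $\eta=(x,y)$. Each chart gives a differential homomorphism $\mathcal R\to K[U]$, written $Q\mapsto Q_U$.

A **datum** consists of a nonzero $\Phi\in\mathcal R$ and finitely many $P_i\in\mathcal R[1/\Phi][T_1,\dots,T_n]$. It **works** for $U$ if the set $U_\Phi=\{u\in U:\Phi_U(u)\ne0\}$ is nonempty and the following hold.

* **(a)** For each $u\in U_\Phi$, evaluating the coefficients of the $P_i$ at $u$ gives equations of a small variety $V_u\ni u$ of dimension at most $j$.
* **(b)** On every curve $\gamma\subset\overline U$ meeting $U_\Phi$, every coefficient of every $P_i$ restricts to a rational function with zero differential.

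**Proposition 7.** There are a finite list of data and a number $p_0$, depending only on $n,e,j$, such that for every chart in characteristic $0$ or greater than $p_0$, some datum on the list works.

*Proof.* Suppose not, and enumerate the countably many data. There are charts $U_\nu$ over fields $K_\nu$, of characteristic $0$ or greater than $\nu$, for which none of the first $\nu$ data works.

Pass to a diagonal subsequence so that, for each $Q\in\mathcal R$, the function $Q_{U_\nu}$ is either zero for all large $\nu$ or nonzero for all large $\nu$. The elements of the first kind form a prime ideal $\mathfrak I$. It is stable under the $\partial_a$, and $\mathfrak I\cap\mathbb Z=0$.

Apply Lemma 5 to $L=\operatorname{Frac}(\mathcal R/\mathfrak I)$. Lift finitely many of the resulting generators, enough to generate the ideal, to $P_i\in\mathcal R[1/\Phi_0][T]$ with $\Phi_0\notin\mathfrak I$.

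*Arranging (a).* Take a finitely generated subring $\mathcal R_0\subset\mathcal R$ containing $\eta$, $\Phi_0$ and the numerators of the coefficients. The ideal $\mathfrak I_0=\mathfrak I\cap\mathcal R_0$ is finitely generated. Hence, for large $\nu$, evaluation at any point of $(U_\nu)_{\Phi_0}$ factors through
$$(\mathcal R_0/\mathfrak I_0)[1/\Phi_0]\subset L.$$
In this ring $P_i(\eta)=0$. By (C), after multiplying $\Phi_0$ by an element outside $\mathfrak I$, condition (a) holds for all large $\nu$.

*Failure of (b).* Enumerate $\mathcal R\setminus\mathfrak I$ as $Q_1,Q_2,\dots$, and put $\Phi_l=\Phi_0Q_1\cdots Q_l$. For fixed $l$ and large $\nu$, the datum $(\Phi_l,(P_i))$ does not work for $U_\nu$, and only (b) can fail.

So there are $\nu_l\ge l$ and curves $\gamma_l\subset\overline{U_{\nu_l}}$, meeting $(U_{\nu_l})_{\Phi_l}$, on which some coefficient $b$ has nonzero differential. Restrict to infinitely many $l$ for which $b$ is the same.

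Each function field $K_{\nu_l}(\gamma_l)$ has a nonzero $K_{\nu_l}$-derivation $w_l$ sending all coordinates to polynomials of degree at most $ne$. To see this, choose a coordinate $z$ that is a separating variable. For each coordinate $z_a$, let $f_a(z,z_a)=0$ be the irreducible equation of the corresponding plane projection. It has degree at most $e$, and its derivative $f_{a,2}$ in the second variable is nonzero on $\gamma_l$. Take
$$w_l=\Big(\prod_af_{a,2}(z,z_a)\Big)\frac d{dz}.$$
Then $w_l(b)\ne0$. Also, $w_l$ satisfies (2), because the monomials of degree at most $E$ span at most $eE+1$ dimensions over $K_{\nu_l}$.

Let $(M,w)$ be a nonprincipal ultraproduct of these fields with derivation. Restriction to the $\gamma_l$ gives a homomorphism $\mathcal R\to M$. Its kernel is exactly $\mathfrak I$, since $Q_i$ is nonzero on $\gamma_l$ for $l\ge i$. Thus $L\subset M$, and $w$ is ruling.

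Hypothesis 1 of Lemma 6 is the chain rule. Hypothesis 2 holds with $\kappa$ the classes of the coefficients of the polynomials $w_l(x_a)$, whose degrees are bounded. But $b\in L^{\mathcal F}$ and $w(b)\ne0$, contradicting Lemma 6. ∎

**Proposition 8.** Let $U$ be a chart with $\deg g_a\le d$, in characteristic $0$ or greater than $Cd$, where $C=C(n,e)$ is sufficiently large. There are a polynomial $F$ of degree $O(d)$, not identically zero on $U$, and small varieties $V_u\ni u$ of dimension at most $j$, for $u\in U\setminus Z(F)$, such that $V_u$ is constant on $\gamma\cap(U\setminus Z(F))$ for every curve $\gamma\subset\overline U$.

*Proof.* By Cramer's rule, $\Delta\partial_a$ is induced by a polynomial vector field of degree at most $cd$. So for fixed $Q\in\mathcal R$, the function $Q_U$ is a polynomial of degree $O_Q(d)$ divided by $\Delta^{O_Q(1)}$.

Choose a working datum from the finite list, and let $F$ be such a numerator of $\Phi_U$. Every coefficient $b$ of the $P_i$ is a quotient of polynomials of degree $O(d)$, with denominator nowhere zero on $U\setminus Z(F)$.

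If $b$ were nonconstant on a curve $\gamma\subset\overline U$ meeting this set, Bézout's theorem would give $[K(\gamma):K(b)]=O(d)$. By the assumption on the characteristic, this extension would be separable. Then $db\ne0$, contrary to (b). Thus the equations of $V_u$ are constant along $\gamma$. ∎

## 5. Finding a reduced component

For polynomials $f_1,\dots,f_c$ in $(x,y)$ of degree at most $d$, write
$$f_a(x,y)-f_a(x,z)=\sum_bM_{ab}(x,y,z)(y_b-z_b),\qquad \deg M_{ab}<d.$$
The *Bezoutian* $\beta_f=\det M$ has degree at most $cd$, and $\beta_f(x,y,y)=\det(\partial f_a/\partial y_b)$. Cramer's rule gives
$$(y_b-z_b)\beta_f\in\big(f_a(x,y)-f_a(x,z)\big)_{a\le c}.\tag{4}$$
The same construction applies without the variables $x$.

The next lemma is a form of Scheja–Storch duality. Its use for Hilbert functions follows the spirit of Chardin–Philippon [CP].

**Lemma 9.** Let $f_1,\dots,f_c\in K_0[y_1,\dots,y_c]$ have degree at most $d$, where $K_0$ is any field. Let $A$ be the product of the local rings of $K_0[y]/(f)$ at some isolated points of its spectrum. Then $A$ is spanned by monomials of degree at most $cd$.

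*Proof.* We may assume $K_0$ algebraically closed. View $\beta_f$ in $A\otimes A$, and define
$$\theta:A^*\to A,\qquad \ell\mapsto(1\otimes\ell)(\beta_f).$$
By (4), $\theta$ is $A$-linear. A nonzero kernel would contain a simple submodule, and hence the evaluation functional at one of the points $q$. Its image is $\beta_f(y,q)$, which is nonzero by (B). So $\theta$ is injective, hence bijective. Its image lies in the span of the stated monomials. ∎

**Lemma 10.** Let $X$ have complexity at most $d$. Let $W_1,\dots,W_r$, with $r\ge1$, be distinct irreducible components of $X$ of dimension $j$, where $1\le j<n$. In suitable linear coordinates there are $g_1,\dots,g_c,h$ of degree $O(d)$ such that

* every $g_a$ vanishes on all the $W_i$;
* $Z(g)\setminus Z(h)$ is a chart, open and dense in one of the $W_i$.

*Proof.* Choose general coordinates, so that projection to $x$ extends to a finite separable morphism from the projective closure of each $W_i$ to $\mathbb P^j$. Put
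$$K_0=K(x),\qquad \delta=\sum_i\deg W_i,\qquad t=n^2d.$$
Let $\mathcal O_i$ be the local ring of $\mathbb A^n$ at the generic point of $W_i$. It is a localization of $K_0[y]$ at a maximal ideal, with residue degree $\deg W_i$.

*The equations.* Let $J$ be generated by the polynomials of degree at most $t$ vanishing on $\bigcup W_i$. Put $A=\prod_i\mathcal O_i/J\mathcal O_i$.

Take $c$ general linear combinations of the defining equations of $X$. They lie in $J$, and their zero set has every $W_i$ as a component. By Lemma 9, $A$ is spanned over $K_0$ by monomials in $y$ of degree at most $cd$.

Suppose every $\mathcal O_i/J\mathcal O_i$ has length at least two. Then $2\delta$ of these monomials are independent over $K_0$. Multiplying them by monomials in $x$ shows that the image of $K[x,y]_{\le t}$ in $A$ has dimension at least $2\delta\binom{t-cd+j}{j}$.

By (A) and the definition of $J$, this dimension is at most $\delta\binom{t+j}{j}$. That is impossible, since
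$$\binom{t-cd+j}{j}\Big/\binom{t+j}{j}=\prod_{a=1}^j\Big(1-\frac{cd}{t+a}\Big)\ge1-\frac{jc}{n^2}\ge\frac34.$$

So for some $W=W_i$, the ideal $J\mathcal O_i$ is maximal. Choose generators $g_1,\dots,g_c$ of it among the given generators of $J$. They define $W$ as a reduced scheme at its general point, where the projection is étale. Hence $\Delta$ is not identically zero on $W$.

*Removing the rest of $Z(g)$.* Let $\bar y$ be the restriction of $y$ to $W$. Taking traces coefficientwise in $y$, put
$$h_0(x,y)=\operatorname{Tr}_{K(W)/K(x)}\beta_g(x,y,\bar y).$$
The homogeneous coordinate ring of the projective closure of $W$ is finite over $K[x_0,\dots,x_j]$. So the trace of a polynomial function of degree at most $a$ is a polynomial of degree at most $a$. Thus $h_0$ is a polynomial of degree at most $ct$.

By (4), $\beta_g(a,b,z)=0$ whenever $(a,b)$ and $(a,z)$ are distinct points of $Z(g)$. Over general $a$, the trace is the sum over the fibre of $W$. It follows that $h_0=\Delta$ on $W$.

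Now let $(a,b)\in Z(g)\setminus W$. The function $\beta_g(x,b,\bar y)$ vanishes on the whole fibre of $W$ over $a$. The non-leading coefficients of its minimal polynomial over $K(x)$ therefore vanish at $a$ (Atiyah–Macdonald, 5.14–5.15). So does its trace, which gives $h_0(a,b)=0$.

Thus $h=h_0\Delta$ has the required properties. ∎

## 6. Proof of Theorem 4

If $X=\mathbb A^n$, use the constant label $\mathbb A^n$. Otherwise we prove the following statement by induction on $j<n$, and then take $X'=\emptyset$.

> Let $X,X'$ have complexity at most $d$, and let $S=X\setminus X'$ have dimension at most $j$. In characteristic $0$ or greater than $C_jd$, there are small varieties $V_x\ni x$ of dimension at most $j$, for $x\in S$, with this property: if a curve meets $S$ in infinitely many points, then all but $C_jd$ of its points lie in $S$ and have the same label.

For $j=0$, take $V_x=\{x\}$.

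For $j\ge1$, start with $Y_0=X$. Suppose a closed set $Y_a\subset X$ has been constructed and $\dim(Y_a\setminus X')=j$. The $j$-dimensional components of $Y_a$ not contained in $X'$ are components of the *original* set $X$.

Apply Lemma 10 to these components of $X$, obtaining $g,h$ and a chart $U$. Apply Proposition 8 to $U$, obtaining $F$. Put
$$Y_a'=Y_a\cap Z(g),\qquad Y_{a+1}=Y_a'\cap Z(hF).$$
The component $\overline U$ is not contained in $Y_{a+1}$. So the process stops at some $Y_b$ with $\dim(Y_b\setminus X')<j$.

The number of steps may be large, but **the degrees do not accumulate**. Each step only adds equations, and Lemma 10 is always applied to $X$ with the same $d$. Hence all $Y_a$ and $Y'_a$ have complexity $O(d)$, uniformly in $a$.

The set $S$ is now partitioned into pieces of two kinds:

* the sets $Y_a\setminus(Y'_a\cup X')$ and $Y_b\setminus X'$, which have dimension less than $j$;
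* the sets $Y'_a\setminus(Y_{a+1}\cup X')=U\setminus(Z(F)\cup X')$.

Every piece is a difference of two closed sets of complexity $O(d)$. Label pieces of the first kind by induction, and pieces of the second kind by Proposition 8.

A curve meeting $S$ in infinitely many points meets some piece in infinitely many points. By Bézout's theorem, all but $O(d)$ of its points lie in that piece. There its label is constant with $O(d)$ further exceptions. Choosing $C_j$ large enough completes the induction. ∎

## 7. The incidence theorems

A **block** is a triple $(V,\mathcal P_V,\Gamma_V)$, where $V$ is a small variety containing the finite point set $\mathcal P_V$ and the finite set of curves $\Gamma_V$. Write $m_V$ and $N_V$ for their sizes. Blocks are *disjoint* if they share neither points of their point sets nor curves. Blocks with $m_VN_V=0$ are discarded.

**Lemma 11.** Let $X,d$ be as in Theorem 4. For finite $\mathcal P\subset X$ and any finite set $\Gamma$ of curves, there are disjoint blocks of dimension at most $\dim X$, formed from $\mathcal P$ and $\Gamma$, such that
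$$I(\mathcal P,\Gamma)\le O(d|\Gamma|)+\sum_VI(\mathcal P_V,\Gamma_V).$$

*Proof.* A curve not contained in $X$ contributes at most $ed$ incidences. Give each curve in $X$ the label shared by almost all its points. This variety contains the curve. Group points and curves by label. Each curve has $O(d)$ incidences with points of other labels. ∎

### Proof of Theorem 1

Consider a block of dimension $j\ge2$. Write $\tau=\tau_j$ and put
$$D=\big\lceil(m_V^k/N_V)^{1/\tau}\big\rceil.$$
Choose a linear map $\pi:\mathbb C^n\to\mathbb C^j$ with real coefficients that is dominant on $V$ and injective on $\mathcal P_V$. Apply (D) to $\pi(\mathcal P_V)$, obtaining $f$.

Suppose the $i$-th cell contains $m_i$ projected points and meets the projected real loci of $N_i$ curves. We have $a\le k-1+\binom ak$ for every integer $a\ge0$. So this cell accounts for at most $(k-1)N_i+\lambda m_i^k$ incidences. By (D) and (E), the cells together contribute
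$$O\big(DN_V+m_V^kD^{-j(k-1)}\big)=O(DN_V).$$

The remaining points lie in $V\cap Z(f\circ\pi)$, which has dimension less than $j$ and complexity $O(D)$. By Lemma 11, we can replace the block by disjoint blocks of smaller dimension. The total number of incidences lost is
$$O(DN_V)=O\big(m_V^{k/\tau}N_V^{1-1/\tau}+N_V\big).\tag{5}$$

Start with the block $(\mathbb C^n,\mathcal P,\Gamma)$. For $j=n,n-1,\dots,2$, replace every block of dimension $j$ in this way. The blocks remain disjoint, and those of dimension $j$ have $N_V\le B_j$. Hölder's inequality bounds the loss at stage $j$ by a constant times
$$N+B_j^{(k-1)/\tau}\sum_Vm_V^{k/\tau}N_V^{1-k/\tau}\le N+B_j^{(k-1)/\tau}m^{k/\tau}N^{1-k/\tau}.$$
Each final block has dimension at most one, so it contains at most one curve. These blocks contribute at most $m$ incidences. This proves the main inequality.

For (1), take $k=2$, $\lambda=1$ and $Y=N^{n/(n-1)}$. The $j$-th summand is $O(Y(m/Y)^{2/(j+1)})$. This expression is at most $m$ when $m\ge Y$, and otherwise is largest for $j=n$. ∎

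### Proof of Theorem 2

Let $\mathcal P$ be the set of two-rich points, and start with the block $(\mathbb A^n,\mathcal P,\Gamma)$.

For a block of dimension $j\ge3$, choose $j$ coordinates that are algebraically independent on $V$. There is $d=O(N_V^{1/(j-1)})$ with
$$\binom{d+j}{j}>N_V(ed+1).$$
Hence some nonzero polynomial $f$ of degree at most $d$ in these coordinates vanishes on all curves of the block. Points outside $Z(f)$ have no incidences within the block.

Apply Lemma 11 to $V\cap Z(f)$. The condition on the characteristic holds if $c_0$ is small enough. We obtain blocks of smaller dimension and lose $O(N_VB_j^{1/(j-1)})$ incidences. Do this for $j=n,\dots,3$.

Two distinct curves meet in at most $e^2$ points. So a block of dimension two has at most $m_V+e^2N_V^2\le m_V+e^2N_VB_2$ incidences. A block of smaller dimension has at most $m_V$. Therefore
$$2|\mathcal P|\le I(\mathcal P,\Gamma)\le|\mathcal P|+O\Big(N\sum_{j=2}^nB_j^{1/(j-1)}\Big).\qquad∎$$

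### Sharpness

Write $[a]=\{1,\dots,a\}$. Slicing by coordinate hyperplanes shows that a variety of dimension $i$ and bounded degree contains $O(a^i)$ points of a cubical grid of side $a$.

For Theorem 2, take the $N=na^{n-1}$ axis-parallel lines through $[a]^n$. They have $a^n$ two-rich points. Counting their intersections with the coordinate hyperplanes gives $B_j=O(a^{j-1})$.

For (1), use Elekes's construction. Take $\mathcal P=[a]\times[2ab]^{n-1}$ and the lines
$$t\mapsto(t,tu+v),\qquad u\in[b]^{n-1},\quad v\in[ab]^{n-1}.$$
Then $N=(ab^2)^{n-1}$ and $I=aN\asymp m^{2/(n+1)}N^{n/(n+1)}$. For lines in a small $j$-fold, both $u$ and $v$ lie in bounded-degree varieties of dimension at most $j-1$, namely its sections at infinity and at $t=0$. Hence $B_j=O((ab^2)^{j-1})$, as required.

## 8. Proof of Corollary 3

We use a classical theorem of Severi and Segre (see [R]): an irreducible complex projective threefold with infinitely many lines through its general point is a linear space, is a quadric, or is covered by planes.

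Apply (5) to $\mathbb C^4$, and then to the resulting three-dimensional blocks of degree at most two. Each of the latter has $O(q_3)$ lines, as one sees by taking the real or imaginary part of its equation. By Hölder's inequality, the losses are within the claimed bound.

Put $H(m,N)=m^{2/3}N^{1/3}q_2^{1/3}+m+N$. By Hölder's inequality again, it suffices to prove $I=O(H)$ whenever the points lie in a set $V$ of one of the following two types. In both cases, lines not contained in $V$ contribute $O(N)$.

*Sets of bounded complexity and dimension at most two.* Treat the boundedly many components separately. Components of dimension at most one contribute $O(m+N)$. A plane contributes $O(H)$ by the Szemerédi–Trotter theorem, since its real points lie in a real plane.

On any other irreducible surface, the lines through a smooth point are components of its intersection with the tangent plane. There are $O(1)$ of them. The singular locus has bounded complexity and dimension at most one. Such a surface therefore contributes $O(m+N)$.

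*Irreducible hypersurfaces of degree between 3 and 27.* The directions of the lines of $V$ through $x$ form a set $\Sigma_x\subset\mathbb P^3$, defined by the homogeneous Taylor terms of the equation of $V$. It has $O(1)$ components. Call $x$ *tame* if all of them are points or lines.

A general point is tame. Indeed, if $\Sigma_x$ is infinite for general $x$, it contains a line by the Severi–Segre theorem. It also lies in the plane conic defined by the second fundamental form, which is nonzero because $V$ is not a hyperplane. That conic is then a union of lines.

By quantifier elimination, the non-tame points lie in a closed set of bounded complexity and dimension at most two. They are covered by the first case.

A tame point lies in $O(1)$ planes contained in $V$, and so does any line through it. All but $O(1)$ lines of $V$ through the point lie in those planes. Summing the planar bound over these planes and using Hölder's inequality gives $O(H)$. ∎
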